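# Commensurators of normal subgroups of mapping class groups: one pair of pants suffices

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $S=S_{g,n}$ be the oriented surface of genus $g$ with $n$ punctures. Write $\mathrm{Mod}^\pm(S)\supset \mathrm{Mod}(S)\supset \mathrm{PMod}(S)$ for its extended, ordinary and pure mapping class groups. Call $N\le \mathrm{Mod}^\pm(S)$ **rigid** if every isomorphism between finite index subgroups of $N$ is conjugation by a unique element of $\mathrm{Mod}^\pm(S)$. If $N$ is rigid and normal in $\mathrm{Mod}^\pm(S)$, the natural maps
$$\mathrm{Mod}^\pm(S)\to \mathrm{Aut}(N)\to \mathrm{Comm}(N)$$
are isomorphisms.

### Previous results

Kida [Ki] proved that the Torelli group $\mathcal I(S)$ and the Johnson kernel $\mathcal K(S)$ are rigid when $g=1,\ n\ge3$, when $g=2,\ n\ge 2$, and when $g\ge3$. This extended work of Farb–Ivanov [FI] and Brendle–Margalit [BM1] on closed surfaces. Kida–Yamagata [KY] added $\mathcal I(S_{2,1})$. These methods do not reach $\mathcal K(S_{2,1})$, because the complex of separating curves of $S_{2,1}$ is a forest.

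The strongest general results we know of are the following.

* **Brendle–Margalit [BM2].** A normal subgroup $N$ of $\mathrm{Mod}^\pm(S_{g,0})$ is rigid if $g\ge 3\hat g(N)+1$. Here $\hat g(N)$ is the least genus of a subsurface with connected boundary containing a region $Q$ of the following kind: some pure element of $N$ has one Nielsen–Thurston component nonperipheral in $Q$, and all others disjoint from $Q$. Their Conjecture 1.5 states that $g\ge 2\hat g(N)+1$ suffices.
* **McLeay [M].** The analogous theorem holds for punctured surfaces, under similar one-third bounds on both the genus and the number of punctures. McLeay conjectured that it suffices for $N$ to have nontrivial elements supported in two disjoint subsurfaces whose boundaries are connected and not isotopic.

### New results

We prove both conjectures. Call $N$ **commensurated** if $N\cap fNf^{-1}$ has finite index in $N$ for every $f\in\mathrm{Mod}(S)$. Normal subgroups and their finite index subgroups are examples.

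**Theorem A.** *Let $N\le\mathrm{Mod}^\pm(S)$ be commensurated. Let $P\subset S$ be a pair of pants, one of whose holes may be a puncture, whose complement has exactly two components. Suppose that each component has negative Euler characteristic and supports a nontrivial element of $N$. Then $N$ is rigid.*

**Corollary B.** *The two conjectures above are true, and hold for all commensurated subgroups.*

**Corollary C.** *Let $N\le \mathrm{Mod}^\pm(S_{g,n})$ be commensurated.*

1. *If $2g+n\ge5$ and $N\supset\mathcal K(S)$, then $N$ is rigid. In particular $\mathrm{Comm}(\mathcal K(S_{2,1}))\cong\mathrm{Mod}^\pm(S_{2,1})$.*
2. *If $2g+n\ge7$ and $N$ contains a term of the derived series of $\mathcal K(S)$, then $N$ is rigid. This applies to every term of the Johnson filtration.*

Part 1 contains Kida's commensurator theorems and adds the missing case $\mathcal K(S_{2,1})$. It fails for $2g+n=4$, where $\mathcal K(S)$ is free. For the Johnson filtration, [BM2] treats closed surfaces with $g\ge7$ and [M] treats $g,n\ge5$. The closed case $g\ge4$ was announced by Bridson–Pettet–Souto (see [BM2]).

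The pair of pants in Theorem A cannot be replaced by an annulus, and the bound $2\hat g+1$ is optimal. Indeed, in even genus Clay–Mangahas–Margalit [CMM] construct normal subgroups that contain elements supported on exactly half of the surface and are infinite free products of copies of $F_\infty\times F_\infty$.

### Method

As in [BM2], we make $\mathrm{Comm}(N)$ act on subsurfaces. We do not, however, compute the automorphism group of any complex.

If $P$ has three boundary curves, we show that commensurations distort intersection numbers boundedly, and then apply quasi-isometric rigidity. If $P$ has a puncture, we recover the circle at infinity of the point-pushing group from a family of trees. The use of hexagons and of forgetful maps to trees follows [Ki, KY].

## 2. Quoted results

From now on $N$ and $P$ are as in Theorem A, so $\chi(S)\le-3$. Curves, arcs and subsurfaces are taken up to isotopy, and endpoints of arcs may slide along the boundary. We write $t_\gamma$ for a Dehn twist and $\sigma(f)$ for a canonical reduction system. We use standard material from [FM], together with the following.

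**(Q1)** [I1, BLM] Let $L$ be the kernel of the action of $\mathrm{PMod}(S)$ on $H_1(S;\mathbb Z/3)$.

* If $f\in L$ preserves a multicurve, it preserves each curve, its sides, and each complementary component. Its restriction to a component is trivial or of infinite order. On each component of $S\setminus\sigma(f)$ it is trivial or pseudo-Anosov.
* Commuting elements have disjoint canonical reduction systems.
* An infinite subgroup of a mapping class group either contains a pseudo-Anosov or has a nonempty canonical reduction system. That system depends only on its commensurability class.
* Call a subgroup *nonelementary* if it contains two independent pseudo-Anosovs. Its centralizer is then finite, and its infinite normal subgroups are nonelementary.
* Abelian subgroups of $\mathrm{Mod}(S)$ have rank at most $\xi=3g-3+n$.

**(Q2)** [I2, Ko] $\mathrm{Mod}(S)$ is rigid.

**(Q3)** [BKMM, Theorem 1.1] Every quasi-isometry of $\mathrm{Mod}^\pm(S)$ is at bounded distance from a left multiplication.

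**(Q4)** [CR, Corollary D], [W, Theorem 2.10] A family of pairs of multicurves has bounded intersection numbers if and only if the subsurface distances $d_W$ are uniformly bounded over the family. Here $W$ ranges over the subsurfaces, including annuli, that are cut by both multicurves.

**(Q5)** [H, §1] Let $R$ have one boundary component and $\chi(R)<0$. A system of disjoint arcs with ends on $\partial R$ *fills* if it cuts $R$ into discs and once-punctured discs. Any two filling systems are connected through filling systems by adding and deleting arcs.

**(Q6)** [KLS, Theorem 7.1] Let $\bar S$ be $S$ with a puncture $p$ filled in, and let $c$ be an essential curve of $\bar S$. The curves of $S$ that map to $c$ span a tree in the curve complex. It is $\pi_1(\bar S,p)$-equivariantly isomorphic to the tree dual to the lifts of $c$ in the universal cover of $\bar S$.

## 3. The commensurator acts on subsurfaces

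Replace $N$ by $N\cap L$. The hypotheses persist, since the elements they provide have infinite order. Put $A=\mathrm{Comm}(N)$. The letters $\Gamma,\Gamma'$ denote finite index subgroups of $N$, and $\varphi:\Gamma\to\Gamma'$ denotes a representative of $\psi\in A$.

A **domain** $R$ is a component of the complement of a possibly empty multicurve. Let $\Gamma_R$ consist of the elements of $\Gamma$ supported in $R$, with boundary twists allowed. Let $\Gamma^R$ consist of the elements that preserve $R$ and act trivially on it. Call $R$ **thick** if some element of $N$ preserves $R$ and acts nontrivially on it. Thickness is $\mathrm{Mod}(S)$-invariant.

**Lemma 1.** *An infinite subgroup of $\mathrm{PMod}(R)$ commensurated by $\mathrm{PMod}(R)$ is nonelementary. If $R$ is thick, then $\Gamma_R$ acts nonelementarily on $R$.*

*Proof.* The canonical reduction system of such a subgroup is $\mathrm{PMod}(R)$-invariant, hence empty. So the subgroup contains a pseudo-Anosov, together with a power of each of its conjugates.

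For the second claim we use the commutator trick of [BM2]. Let $f\in N$ act nontrivially on $R$, and let $\gamma\subset R$ be a curve with infinite $f$-orbit. For suitable $m$, the element $t_\gamma f^mt_\gamma^{-1}f^{-m}=t_\gamma t_{f^m\gamma}^{-1}$ lies in $\Gamma_R$ and acts nontrivially on $R$. Now apply the first claim. ∎

In particular, the fixed points of pseudo-Anosovs in $\Gamma$ are dense in $\mathcal{PML}(S)$. Since $\mathrm{Mod}^\pm(S)$ acts faithfully on curves, $\Gamma$ has trivial centralizer. Thus the mapping classes that commensurate $N$ embed in $A$, and we call these elements of $A$ **geometric**. They include $\mathrm{Mod}(S)$. For $f\in\Gamma$ we have $\psi f\psi^{-1}=\varphi(f)$ in $A$.

**Lemma 2.** *Theorem A follows if $\mathrm{Mod}(S)$ has finite index in $A$.*

*Proof.* Conjugation by $\psi\in A$ is then a commensuration of $\mathrm{Mod}(S)$. By (Q2), any representative $\varphi$ agrees with conjugation by some $h\in\mathrm{Mod}^\pm(S)$ on a finite index normal subgroup $\Gamma_0$ of its domain. For every $f$ in the domain, $f^{-1}h^{-1}\varphi(f)h$ centralizes $\Gamma_0$ and is therefore trivial. Triviality of centralizers also gives uniqueness of $h$. The argument applies equally to the original $N$. ∎

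Let $\mathcal P$ be the set of thick domains $R$ such that, for some $f\in N\setminus\{1\}$, $R$ is a component of $S\setminus\sigma(f)$ on which $f$ is trivial.

**Lemma 3.** *The action of $\mathrm{Mod}(S)$ on $\mathcal P$ extends to an action of $A$ that preserves inclusion and disjointness. The group $\varphi([\Gamma_R,\Gamma_R])$ is supported in $\psi R$ and is nonelementary there. Moreover $\varphi(\Gamma^R)=\Gamma'^{\,\psi R}$, and $\Gamma^R$ determines $R\in\mathcal P$.*

*Proof.* Let $1\ne f\in\Gamma$, and let $C$ be its centralizer in $\Gamma$. Let $R_1,\dots,R_k$ be the thick components of $S\setminus\sigma(f)$ on which $f$ is trivial. On every other component, $C$ acts through a cyclic group. Hence for $K\le C$, the group $[K,K]$ is supported in those $R_j$ on which $K$ acts nontrivially. Define $C'$ and $R_1',\dots,R_l'$ in the same way for $\varphi(f)$.

The groups $\varphi(\Gamma_{R_j})$ are pairwise commuting, nonabelian, and normal in $C'$. Each therefore acts nontrivially on some $R_i'$. By normality and Lemma 1 it acts nonelementarily there, so the others act trivially there. Thus $k\le l$, and by symmetry $k=l$. So $\varphi(\Gamma_{R_j})$ acts nontrivially on exactly one $R_i'$, which we call $\psi R_j$.

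The group $\varphi([\Gamma_{R_j},\Gamma_{R_j}])$ is supported in $\psi R_j$ and is nonelementary there. This description shows that $\psi R_j$ does not depend on $f$ or on the representative $\varphi$. It also shows that we obtain an action preserving inclusion and disjointness.

Any subgroup of $\Gamma$ supported in $R$ and nonelementary on $R$ has centralizer $\Gamma^R$. This gives $\varphi(\Gamma^R)=\Gamma'^{\,\psi R}$.

Finally, $\Gamma^R$ contains an element whose reduction system includes $\partial R$, and it acts nontrivially on every other thick component of $S\setminus\partial R$. So $R$ is the largest thick domain on which $\Gamma^R$ acts trivially. ∎

By (Q1) we obtain:

> **(3.1)** If $R,R'\in\mathcal P$ and $\Gamma^R$ commutes with $\Gamma^{R'}$, then $i(\partial\psi R,\partial\psi R')=0$ for all $\psi\in A$.

A **piece** is a subsurface $R$ with one or two boundary curves such that $R$ and its complement $R^c$ are connected and have negative Euler characteristic. It is **active** if it supports a nontrivial element of $N$.

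**Lemma 4.** *Let $R$ be an active piece. Then some $f\in\Gamma_R$ has $\sigma(f)=\partial R$, and the centralizer of $\Gamma_R$ in $\Gamma$ is $\Gamma^R=\Gamma_{R^c}$. Consequently every piece properly containing $R$ is thick, and $R^c\in\mathcal P$ whenever $R^c$ is thick.*

*Proof.* If $R$ is thick, use Lemma 1. Otherwise $\Gamma_R$ consists of multitwists about $\partial R$. Two boundary curves can be exchanged by a mapping class, so some such multitwist involves all of $\partial R$. An element of $\Gamma$ commuting with it preserves $R$, and acts trivially there because $R$ is not thick. ∎

We write $R-a$ for $R$ cut along an arc $a$. We write $R+b$ for a regular neighbourhood of the union of $R$ and an arc or curve $b$.

## 4. Pants with three boundary curves

In this section $P$ has three boundary curves.

### 4.1 Tame pairs

Call $x,y\in\mathcal P$ **tame** if
$$\sup_{\psi\in A}\ i(\partial\psi x,\partial\psi y)<\infty .$$
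By (Q4), this means that the distances $d_W(\partial\psi x,\partial\psi y)$ are bounded independently of $\psi$ and $W$.

A **clique** is a set of pairwise tame elements. Let $T(F)$ be the set of elements tame with every element of $F$. For finite $F$, write $x\in\mathrm{acl}(F)$ if $x$ has finite orbit under the pointwise stabilizer of $F$ in $A$. A subset of $\mathcal P$ **fills** $S$ if its boundary curves do. It then has a finite filling subset.

**Lemma 5.**

1. *If $x,y\in T(F)$ and $x\in\mathrm{acl}(F)$, then $x,y$ are tame.*
2. *Suppose that for $i=0,1,2$ consecutive terms of the sequence $x,u_i,v_i,y$ are tame. Suppose also that $x\in\mathrm{acl}(u_i,u_j)$ and $y\in\mathrm{acl}(v_i,v_j)$ for $i\ne j$. Then $x,y$ are tame.*
3. *A clique that fills $S$ lies in a unique maximal clique.*

*Proof.* Suppose that $x\in\mathrm{acl}(F)$ and $\partial\psi x$ cuts $W$. We claim that $\partial\psi z$ cuts $W$ for some $z\in F$. Otherwise, take a curve in $W$ that crosses $\partial\psi x$. Its twist fixes $\psi F$ pointwise and gives $\psi x$ an infinite orbit, a contradiction.

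Part 1 now follows from the triangle inequality for $d_W$.

In part 2, let $W$ be cut by $\partial\psi x$ and $\partial\psi y$. By the claim, at most one $\partial\psi u_i$ and at most one $\partial\psi v_i$ fails to cut $W$. So all terms of one sequence cut $W$, and the triangle inequality applies again.

For part 3, let $F$ be finite and filling. Only finitely many multicurves have bounded intersection with it, so $T(F)\subset\mathrm{acl}(F)$. By part 1, $T(F)$ is a clique. It contains every clique that contains $F$. ∎

### 4.2 The configuration

One component of $S\setminus P$ has connected boundary. Let $\mathcal Y$ be its $\mathrm{Mod}(S)$-orbit. For $Y\in\mathcal Y$ put $V=Y^c$ and
$$\mathcal S(Y)=\{\,Y+b:\ b\text{ is a nonseparating arc of }V\,\}.$$
We identify $Y+b$ with $b$. For $Z\in\mathcal S(Y)$, both $Y$ and $Z^c$ are active, so $Z,V\in\mathcal P$. In statements about tameness and acl, **$Y$ stands for $V\in\mathcal P$**.

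We use three more terms.

* Two disjoint arcs of $V$ are **linked** if their endpoints alternate on $\partial Y$.
* The elements of $\mathcal Y$ inside $Z$ are the subsurfaces $Z-a$, where the arc $a$ joins the two boundary curves of $Z$. Two distinct ones are **neighbours** if their arcs are disjoint.
* A curve $\gamma$ is **admissible** for $Y$ if $i(\gamma,\partial Y)=2$ and $\gamma\cap V$ is nonseparating. Then $Y+\gamma\in\mathcal S(Y)$, and $\gamma$ crosses the arc defining $Y$ in $Y+\gamma$ once. So $t_\gamma^{\pm1}Y$ is a neighbour of $Y$ in $Y+\gamma$.

**Lemma 6.** *Let $Z\in\mathcal S(Y)$.*

1. *$Y$ and $Z$ are tame.*
2. *If $Y'\in\mathcal Y$ lies in $Z$ and $Y'\neq Y$, then $Z\in\mathrm{acl}(Y,Y')$.*
3. *If $Z'\in\mathcal S(Y)$ shares no boundary curve with $Z$, then $Y\in\mathrm{acl}(Z,Z')$.*
4. *Suppose $F\subset\mathcal S(Y)$ fills $V$, meaning that its arcs cross every nonperipheral curve of $V$. Then every $x\in\mathcal S(Y)\cap T(F)$ is tame with every $y\in T(F\cup\{Y\})$.*

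*Proof.* Part 1 is (3.1).

For part 2, the curves of $Y$ and $Y'$, including their boundaries, fill $Z$. By Lemma 4, $\Gamma^Z$ is then the centralizer of $\Gamma_Y\cup\Gamma_{Y'}=\Gamma^{Y^c}\cup\Gamma^{Y'^c}$. By Lemma 3, an element of $A$ fixing $Y^c$ and $Y'^c$ fixes $Z$. Part 3 is proved in the same way, since the curves of $Z^c$ and $Z'^c$ fill $V$.

For part 4 we may take $F$ finite. Let $\psi$ fix $F\cup\{Y\}$ pointwise. Then $\Gamma'^{\,\psi x}$ commutes with $\Gamma'_Y$, so it is supported in $V$. Hence $\partial\psi x$ lies in $V$, and it has bounded intersection with $F$. This leaves finitely many possibilities for $\psi x$. Apply Lemma 5(1). ∎

### 4.3 An invariant filling clique

**Step 1.** *Let $Y_1$ be a neighbour of $Y$ in $Z$, and let $Z'\in\mathcal S(Y)$ be linked with $Z$. Then $\{Y,Y_1,Z,Z'\}$ is a clique. In particular, neighbours are tame and linked arcs are tame.*

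Write $Y_1=Z-a$ and $Z'=Y+b$. Each of $a$ and $b$ meets the pair of pants $Z\setminus Y$ in two arcs, joining $\partial Y$ to the two curves of $\partial Z$. After an isotopy of $a$, these pairs of arcs coincide.

Then $\gamma=a\cup b$ is a simple closed curve. It lies in $Z'$, misses $Y_1$, crosses $\partial Y$ essentially, and crosses each curve of $\partial Z$ once. Thus
$$Z'\ \supset\ t_\gamma^iY\ \subset\ t_\gamma^iZ\ \supset\ Y_1\qquad(i=0,1,2).$$
The subsurfaces $t_\gamma^iY$ are distinct, and no two of the $t_\gamma^iZ$ share a boundary curve. By Lemmas 5(2) and 6, $Z'$ and $Y_1$ are tame.

Since $Y\in\mathrm{acl}(Z,Z')$ and $Z\in\mathrm{acl}(Y,Y_1)$, Lemma 5(1) shows that $Y,Y_1$ are tame and that $Z,Z'$ are tame.

**Step 2.** *Disjoint arcs $b,b'\in\mathcal S(Y)$ are tame.*

We may assume that they are distinct and unlinked. Then $V-b-b'$ has three boundary circles: one running along $b$ only, one along $b'$ only, and a middle one along both.

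Suppose first that $V-b-b'$ is connected. Choose an essential arc $\alpha$ of $Y$ whose endpoints alternate both with those of $b$ and with those of $b'$. Then $U=(Y+b)-\alpha$ and $U'=(Y+b')-\alpha$ are neighbours of $Y$. They are also neighbours of each other in $(Y+b+b')-\alpha$, being obtained from it by cutting along the cocores of the two bands. So $\{Y,U,U'\}$ is a clique. We have $Y+b\in\mathrm{acl}(Y,U)$ and $Y+b'\in\mathrm{acl}(Y,U')$, and two applications of Lemma 5(1) finish this case.

Now suppose that $V-b-b'$ is disconnected. Since $b$ and $b'$ are nonseparating, one component $M$ has the middle circle as its boundary, and the other component $O$ has the other two. Each meets $\partial Y$ in two segments. We induct on $1-\chi(M)$. Let $F$ consist of the following arcs.

* The arcs of $O$ joining its two segments. These are linked with $b$ and $b'$. They cross every essential curve of $V$ that cannot be isotoped into $M$.
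* The arcs of $M$ joining its two segments, other than $b$ and $b'$. These are nonseparating in $V$, and they cross every essential curve of $V$ lying in $M$. Each is tame with $b$ and $b'$: by the first case if it does not separate $M$, and by induction if it does. There are none if $M$ is a once-punctured disc.

So $F$ fills $V$, and Lemma 6(4) applies.

In both cases, an arc joining the first two boundary circles is linked with both $b$ and $b'$. We use this in the next step.

**Step 3.** *$\mathcal S(Y)$ is a clique, and it is connected under the relation "linked".*

Call a system of disjoint nonseparating arcs *good* if it fills $V$. By Step 2 and Lemma 6(4), a good system $F$ lies in a unique maximal clique $\mathcal L(F)$ of $\mathcal S(Y)$.

A *basis* is a system $B$ that cuts $V$ into a single polygon $\Delta$ containing all the punctures. This polygon has at least four sides coming from $B$. A *star* is an embedded tree in $\Delta$ that contains all the punctures and has a centre and one leg ending on each such side. For each puncture on a leg, push the corresponding side along the leg just past that puncture. The resulting arcs, together with $B$, form a good system.

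Moving the innermost puncture of a leg to an unoccupied centre deletes one arc and leaves the system good. So transferring a puncture between legs does not change $\mathcal L$. By transfers we can put all punctures on the first leg. The braid group of $\Delta$ is transitive on such stars. Each of its standard generators is realized by transfers, using two further legs to exchange two consecutive punctures. Hence all stars give the same clique $\mathcal L_B$.

A nonseparating arc disjoint from $B$ cuts $\Delta$ into two parts, each containing a side. It is therefore disjoint from the system of some star, and so belongs to $\mathcal L_B$.

If two bases $B,B'$ lie in one arc system, then $B\cup B'$ extends to a good system by pushing sides across punctures. This good system lies in $\mathcal L_B\cap\mathcal L_{B'}$, so $\mathcal L_B=\mathcal L_{B'}$. Every filling system contains a basis, so by (Q5) all the $\mathcal L_B$ coincide. Every nonseparating arc belongs to a basis, so $\mathcal S(Y)$ is a clique.

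The same use of (Q5) shows that $\mathcal S(Y)$ is connected under disjointness. The remark ending Step 2 gives connectedness under linking.

**Step 4.** *Every neighbour of $Y$ is tame with every element of $\mathcal S(Y)$.*

The arcs linked with a given element of $\mathcal S(Y)$ fill $V$. Apply Steps 1 and 3 and Lemma 6(4).

For the next step, fix $Z\in\mathcal S(Y)$. Let $a_0,\dots,a_m$ be distinct disjoint arcs that join the two boundary curves of $Z$ and cut $Z$ into discs and once-punctured discs, with $Y=Z-a_0$. Any system of disjoint arcs joining the two boundary curves extends to such a filling system. Put $Y_j=Z-a_j$. By the preceding steps,
$$F=\mathcal S(Y)\cup\{Y_0,\dots,Y_m\}$$
is a clique, and it fills $S$. Let $\Lambda$ be the maximal clique containing it. Write $G(R)$ for the subgroup of $\mathrm{PMod}(S)$ supported in $R$.

**Step 5.** *$\Lambda$ is invariant under $G(V)$.*

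The group $G(Z^c)$ preserves $F$, and hence $\Lambda$.

Let $\delta\subset V$ be a curve with $\delta\cap Z=a_0$, and let $j\ge1$. Then $\delta$ is admissible for $Y_j$. So $t_\delta Y_j$ is a neighbour of $Y_j$ in $Y_j+\delta$. It is also a neighbour of $Y=t_\delta Y$ in $t_\delta Z$.

The curve $\delta$ crosses both boundary curves of $t_\delta Z$ and neither boundary curve of $Y_j+\delta$. By Lemma 6(3),
$$t_\delta Y_j\in\mathrm{acl}(t_\delta Z,\ Y_j+\delta).$$
By Step 4 and Lemma 6(1), every $Y_k$ is tame with $t_\delta Z\in\mathcal S(Y)$ and with $Y_j+\delta\in\mathcal S(Y_j)$. Hence $Y_k$ is tame with $t_\delta Y_j$. By Step 4, $t_\delta Y_j$ is also tame with all of $\mathcal S(Y)$. Thus $t_\delta F\subset\Lambda$, and Lemma 5(3) gives $t_\delta\Lambda=\Lambda$.

It remains to check that $K=\langle G(Z^c),t_\delta\rangle$ equals $G(V)$. The arcs linked with $Z$ form one $G(Z^c)$-orbit, which contains $t_\delta Z$. By Step 3, $K$ is transitive on $\mathcal S(Y)$.

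Let $d_1,d_2$ be the boundary curves of $Z$. The element $(t_{d_1}t_\delta t_{d_2})^2\in K$ exchanges them. By the chain relation, its square is $t_{\partial Y}$ times an element of $G(Z^c)$. So $K$ also contains the stabilizer of $Z$ in $G(V)$, and $K=G(V)$.

**Step 6.** *There is a unique maximal clique $\Lambda_Y$ containing $Y$, $\mathcal S(Y)$ and all neighbours of $Y$. If $Y_1$ is a neighbour of $Y$, then $\Lambda_{Y_1}=\Lambda_Y$.*

For an essential arc $\alpha$ of $Y$, let $\mathcal O(\alpha)$ be the set of neighbours $Z-a$ of $Y$ with $Z\in\mathcal S(Y)$ and $a\cap Y=\alpha$. This is a single $G(V)$-orbit. Indeed, $G(V)$ is transitive on $\mathcal S(Y)$. For fixed $Z$, the possible arcs $a$ differ by half twists of $Z\setminus Y$, and these are realized in $G(V)$ as in Step 5.

Given disjoint arcs $\alpha,\alpha'$, choose the band defining $Z$ so that its ends alternate with the ends of both. Then $\alpha,\alpha'$ extend to disjoint arcs $a,a'$ joining the two boundary curves of $Z$. Include these among the $a_j$. Step 5 shows that $\mathcal O(\alpha)\cup\mathcal O(\alpha')$ is a clique.

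Therefore, for each filling arc system $\tau$ of $Y$, the set
$$\{Y\}\cup\mathcal S(Y)\cup\bigcup_{\alpha\in\tau}\mathcal O(\alpha)$$
is a clique that fills $S$. By (Q5) and Lemma 5(3), the maximal clique containing it is independent of $\tau$. This is $\Lambda_Y$.

Now let $Y_1$ be a neighbour of $Y$ in $Z$, and use the notation of Step 5. Both $\Lambda_Y$ and $\Lambda_{Y_1}$ contain $Z$, all the $Y_j$, and $t_\delta Y_1$ for every choice of $\delta$. These elements fill $S$: the $Y_j$ cross every nonperipheral curve of $Z$, and the $t_\delta Y_1$ cross every curve of $Z^c$, including its boundary curves. So $\Lambda_Y=\Lambda_{Y_1}$.

**Step 7.** *$\Lambda_Y$ is invariant under $\mathrm{PMod}(S)$.*

We check this on generators, as in Putman's connectivity trick [P]. By Step 6, $\Lambda_Y$ is invariant under twists about curves that miss $\partial Y$ or meet $V$ in a single nonseparating arc. We claim that such twists generate $\mathrm{PMod}(S)$ whenever $V$ has positive genus and connected boundary, even if $Y$ is a disc or a once-punctured disc.

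For closed $S$, the Lickorish generators can be chosen of this form. In general we induct on $n$, using the Birman exact sequence for a puncture $p$ placed near $\partial Y$. The group $\pi_1(\bar S,p)$ is generated by simple loops in $Y$ and nonseparating simple loops in $V$. If $p\in V$, replace each loop of the first kind by its simple concatenation with one of the second kind. The push along each resulting generator is a product of twists of the required form. This proves the claim.

### 4.4 Conclusion

Put $G=\mathrm{PMod}(S)$, and choose a finite tuple $F$ in $\Lambda_Y$ that fills $S$. Form a graph on the orbit $AF$ by joining $\psi F$ to $\psi sF$, where $s$ runs over a finite symmetric generating set of $G$.

This graph is locally finite, because $sF\subset\Lambda_Y\subset\mathrm{acl}(F)$. It has finitely many $G$-orbits of vertices, because $F$ is a clique. So $G$ acts properly and cocompactly on the component containing $F$, which is therefore quasi-isometric to $G$.

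Let $\psi\in A$ fix $F$. It acts on this component by an isometry, and $\psi(fF)=\varphi(f)F$ for $f\in\Gamma$. By (Q3) there is $h\in\mathrm{Mod}^\pm(S)$ such that $f^{-1}h^{-1}\varphi(f)h$ takes finitely many values as $f$ ranges over $\Gamma$. Hence $\varphi(f)=hfh^{-1}$ on a finite index subgroup, and $\psi$ is geometric.

Thus the stabilizer of $F$ in $A$ is geometric, hence finite. Since $AF$ is a finite union of $G$-orbits, $G$ has finite index in $A$. By Lemma 2, **Theorem A holds when $P$ has three boundary curves.**

## 5. Pants with a puncture

Now let $P$ be a once-punctured annulus. By Section 4 we may assume:

> **(∗)** Let $Z$ be a piece with connected boundary and with $Z^c$ active. If $a$ is a nonseparating arc of $Z$ with $\chi(Z-a)<0$, then $Z-a$ is not active.

Let $Y$ be a component of $S\setminus P$, with $k$ punctures. Put $Z=Y\cup P$ and $V=Y^c$. By Lemma 4, $Z,V\in\mathcal P$.

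Let $X$ be the bipartite graph whose *lower* vertices are the $\mathrm{Mod}(S)$-translates of $Y$, whose *upper* vertices are the translates of $Z$, and whose edges are inclusions. As before, a lower vertex stands for its complement in $\mathcal P$. Taking complements exchanges the roles of upper and lower vertices.

Colour each edge by the puncture it adds. By (Q6), the edges of one colour form a forest.

### 5.1 The stabilizer of $Z$ acts on the graph

**Lemma 7.** *The stabilizer $A_Z$ of $Z$ in $A$ acts on the component of $X$ containing $Z$.*

*Proof.* By symmetry and induction along paths, it suffices to prove the following: if $\psi Z$ is an upper vertex, then $\psi V$ is the complement of an adjacent lower vertex. After composing with a mapping class, we may assume $\psi Z=Z$.

Consider the elements $R\in\mathcal P$ such that $\Gamma^R$ commutes with $\Gamma^Z$ for some $\Gamma$, and $R$ is neither contained in $Z$ nor disjoint from $Z$. This set is $\psi$-invariant. By Lemma 4, it consists of the $R\in\mathcal P$ with $R\supsetneq Z^c$. Since $V$ is minimal in this set, so is $V'=\psi V$.

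Choose $f\in N\setminus\{1\}$ such that $V'$ is a component of $S\setminus\sigma(f)$ on which $f$ is trivial. Put $Q=V'\cap Z$. If $Q$ contains a puncture, join it to $\partial Z$ by an arc $a\subset Q$. Then $(Z-a)^c\subset V'$, and minimality gives equality, as required.

Suppose instead that $Q$ contains no puncture. By (∗), it contains no nonseparating arc of $Z$. So $Q$ is planar, and $Z\setminus Q$ consists of pieces $R_1,\dots,R_l$ with connected boundary, where $l\ge2$. Write $f=f_1\cdots f_l$, with $f_j\ne1$ supported in $R_j$. We derive a contradiction in two cases.

*Case 1: $Y$ is thick.* Then $Y\in\mathcal P$, and every element of $\mathcal P$ disjoint from $Y$ lies in $V$. The domain $\psi Y$ lies in some $R_j$, which is therefore active. Then $R_j^c\in\mathcal P$ is disjoint from $\psi Y$ but does not lie in $\psi V$, a contradiction.

*Case 2: $Y$ is not thick.* Number the pieces so that $R_2$ contains a puncture $p$. Let $R_1^+\subset Z$ be obtained from $R_1$ by adding an arc to $p$. We claim that $R_1^+$ is thick. It suffices to find a thick piece of the same topological type.

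If $Z^c$ has a puncture, join $R_1$ to it inside $V'$. Then $f$ preserves the resulting piece and acts nontrivially on it.

Otherwise $Z^c$ has positive genus. Choose a curve $\gamma$ consisting of an essential arc of $R_1$ and an arc in $V'$ that does not separate $R_1^c$. Let $\gamma'$ be obtained by sliding the second arc across $p$. Some mapping class supported in $R_1^c$ takes $\gamma$ to $\gamma'$. It conjugates
$$u=t_\gamma f^mt_\gamma^{-1}f^{-m}=t_\gamma f_1^mt_\gamma^{-1}f_1^{-m}\qquad\text{to}\qquad u'=t_{\gamma'}f_1^mt_{\gamma'}^{-1}f_1^{-m}.$$
For suitable $m$, both $u$ and $u'$ lie in $N$. The product $uu'^{-1}$ is conjugate to $hf_1^mh^{-1}f_1^{-m}$, where $h=t_{\gamma'}^{-1}t_\gamma$ pushes $p$ once through $R_1$. The pieces $R_1$ and $hR_1$ lie in a common piece of the type of $R_1^+$, and their boundaries cross. Since $\partial R_1\subset\sigma(f_1)$, the element $hf_1^mh^{-1}f_1^{-m}$ acts nontrivially on that piece. This proves the claim.

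Since $\chi(R_2)<0$, the subsurface $Z\setminus R_1^+$ has a puncture or positive genus. In the first case $R_1^+$ lies in a lower vertex, so $Y$ is thick. The second case contradicts (∗). ∎

### 5.2 Recognizing the colours

We use the following fact repeatedly. Let $R$ be a piece with connected boundary, and fill in some punctures of $R^c$. If $R^c$ does not become a disc, then distinct curves of $R$ remain distinct. This always applies when only one puncture is filled in.

**Lemma 8.** *The action in Lemma 7 takes adjacent edges of equal colour to edges of equal colour.*

*Proof.* By symmetry we consider only the edges at an upper vertex $Z_0$, and we may assume $k\ge1$. These edges correspond to arcs from $\partial Z_0$ to the $k+1$ punctures of $Z_0$. We shall define, purely in terms of the bipartite graph, a relation on the lower vertices $Y_0,Y_1\subset Z_0$ with two properties:

* (a) related vertices are joined to $Z_0$ by edges of different colours;
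* (b) $Y_0=Z_0-a_p$ and $Y_1=Z_0-a_q$ are related whenever $a_p,a_q$ are disjoint arcs to distinct punctures $p,q$.

This suffices. Pulling back the colouring by $\psi$ gives a colouring with $k+1$ colours in which disjoint arcs to distinct punctures have distinct colours. Two disjoint arcs to $p$ are both disjoint from some system of $k$ disjoint arcs to the other punctures, so they receive the same colour. Finally, the arcs to $p$ are connected under disjointness, by the usual surgery argument.

Call two vertices *$d$-joined* if infinitely many internally disjoint paths of length $d$ join them. We may always pass to infinitely many such paths with the same sequence of colours.

*Case 1: $k+1<n$.* Relate $Y_0$ to $Y_1$ if some upper vertex $Z'\supset Y_0$ is 3-joined to $Y_1$.

For (b), extend $a_q$ through $Z_0^c$ to a puncture $r$. Let $\gamma$ bound a neighbourhood of the resulting arc from $q$ to $r$, and let $Z'$ be obtained by adding this arc to $Y_0$. The powers of $t_\gamma$, applied to $Z'\supset Y_0\subset Z_0\supset Y_1$, give the required paths.

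For (a), suppose that the colours agree. Then $Y_1$ has the punctures of $Z'$ except for one, say $r$. The paths $Z'\supset Y_i'\subset Z_i'\supset Y_1$ have colours $(r,s,s)$ or $(s,s,r)$ for some $s$. We have $s\ne r$, since each colour forms a forest. Fill in $s$. In the first case $s\notin Z'$ and all the $Y_i'$ become equal. In the second case $s\in Y_1$ and all the $Z_i'$ become equal. Both contradict the fact above.

*Case 2: $k+1=n$, and $Y$ is not a twice-punctured disc.* Each lower vertex now omits exactly one puncture, which we call its colour. Relate $Y_0$ to $Y_1$ if $Y_1$ is the midpoint of a path of length four from $Y_0$ to a vertex $Y'$ that is 4-joined to $Y_0$.

For (a), let the paths be $Y_0\subset Z_i'\supset Y_i'\subset Z_i''\supset Y'$, with lower vertices of colours $p,r,q$. Suppose $p\ne q$. By symmetry we may assume $r\ne p$. Filling in $q$ and $r$ then makes all the $Z_i'$ equal, although $Y_0$ does not become a disc. This is impossible, so $p=q$. Then $r\ne p$, since each colour forms a forest.

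Filling in $p$ identifies $Y_0$ with $Z_i'$ and $Y'$ with $Z_i''$. These two remain distinct, because $p\in Y_i'$. So no path of colour $p$ joins $Y_0$ to $Y'$, and $Y_1$ does not have colour $p$.

For (b), note that $Z_0^c$ has positive genus. Let $h$ push $q$ along a loop that follows $a_q$, crosses $Z_0^c$ in a nonseparating arc $\alpha$, and returns beside $a_q$. This gives a path
$$Y_0\subset Z_0\supset Y_1\subset hZ_0\supset hY_0 .$$
Close up a parallel copy of $\alpha$ along the segment of $\partial Z_0$ that meets $a_p$, and slide it across $p$ along $a_p$. The resulting curve $\gamma$ misses $Y_0$ and the loop, and it crosses $\partial Z_0$ and $\partial Y_1$. So $t_\gamma$ fixes the ends of the path and gives each interior vertex an infinite orbit.

*Case 3: $n=3$, and $Y$ is a twice-punctured disc.* Relate $Y_0$ to $Y_1$ if $Y_0,Z_0,Y_1$ are consecutive vertices of a hexagon.

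For (a), suppose that $Y_0$ and $Y_1$ both have colour $p$. The third lower vertex has another colour, since each colour forms a forest. As in Case 2, $Y_0$ and $Y_1$ then remain distinct when $p$ is filled in. But both become $Z_0$, a contradiction.

For (b), $Y_0$ and $Y_1$ are neighbourhoods of arcs between punctures that meet only at one endpoint. Since $Z_0^c$ has positive genus, a third arc completes them to a nonseparating triangle. The neighbourhoods of its sides and of its pairs of sides form a hexagon. ∎

### 5.3 The circle at infinity

**Lemma 9.** *A finite index subgroup of $A_Z$ is geometric.*

*Proof.* Let $p$ be the puncture of $P$, and let $\mathcal T$ be the tree of colour $p$ through $Z$. By Lemma 8, the subgroup $B\le A_Z$ preserving $\mathcal T$ has finite index.

Fill in $p$ to obtain $\bar S$, and give it a hyperbolic metric of finite area. Let $c$ be the image of $\partial Z$, and let $\pi=\pi_1(\bar S,p)$ be the point-pushing group. The mapping classes fixing $p$ act faithfully on $S^1=\partial\mathbb H^2$, through their action on $\pi$.

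For $f\in\Gamma$, with image $\bar f$ in $\mathrm{PMod}(\bar S)$, the tree $f\mathcal T$ is dual to the geodesic lifts of $\bar fc$. Call these lifts *$\Gamma$-lines*. The image $\bar\Gamma$ of $\Gamma$ is torsion-free and commensurated. It is infinite because $Y$ is active. By Lemma 1, finitely many curves of $\bar\Gamma c$ fill $\bar S$.

It follows that $M=\Gamma\cap\pi$ is exactly the subgroup of $\Gamma$ preserving every tree $f\mathcal T$ with $f\in\Gamma$. Let $\psi\in B$. Since $\psi(f\mathcal T)=\varphi(f)\mathcal T$, we get $\varphi(M)=\Gamma'\cap\pi$.

*A boundary map.* The group $M$ is infinite: it contains the commutator of a push along a simple loop with a suitable power of a pseudo-Anosov in $\Gamma$. By Lemma 1, $M$ contains a pseudo-Anosov, and it contains a power of each $\pi$-conjugate of that element.

Let $\Omega\subset S^1$ be the set of attracting fixed points $m^+$ of those $m\in M$ that are loxodromic on every tree $f\mathcal T$. Then $\Omega$ is dense and contains no endpoint of a $\Gamma$-line. Define $\Omega'$ in the same way for $\Gamma'$. The formula $h(m^+)=\varphi(m)^+$ defines a bijection $h:\Omega\to\Omega'$.

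An oriented edge $e$ of one of the trees determines an open arc $I(e)\subset S^1$. We have $m^+\in I(e)$ exactly when the attracting end of $m$ in that tree lies beyond $e$. Hence
$$h(\Omega\cap I(e))=\Omega'\cap I(\psi e).\tag{5.1}$$

Call an open arc $I$ *good* if $h(\Omega\cap I)$ is an interval in the cyclic order of $\Omega'$. An arc that is a finite union of arcs $I(e)$ is good, and so is the interior of its complement.

Every complete geodesic crosses some $\Gamma$-line, because the curves fill $\bar S$. Given $\zeta\in S^1$ and a compact arc $J$ missing $\zeta$, we can therefore cover $J$ by finitely many arcs $I(e)$ that meet $J$ and whose closures miss $\zeta$. Taking the complement shows that $\zeta$ has arbitrarily small good neighbourhoods.

Now take two unlinked pairs of points of $\Omega$. Join one pair by a chain of overlapping good arcs that misses the other pair. This shows that the image pairs are unlinked. Thus $h$ preserves or reverses the cyclic order, and it extends to a homeomorphism $h_\psi$ of $S^1$.

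By construction $h_\psi fh_\psi^{-1}=\varphi(f)$ on $S^1$ for $f\in\Gamma$, and $\psi\mapsto h_\psi$ is a homomorphism on $B$.

*An invariant Fuchsian group.* Let $\Pi_\Gamma$ be the group of orientation-preserving homeomorphisms of $S^1$ that preserve, for each curve in $\bar\Gamma c$, the set of endpoint pairs of its lifts. It contains $\pi$. By (5.1), $h_\psi\Pi_\Gamma h_\psi^{-1}=\Pi_{\Gamma'}$.

Consider the lifts of a finite filling subset of $\bar\Gamma c$. We claim that $\Pi_\Gamma$ acts freely on ordered pairs of oriented crossing lifts. The endpoints of the lifts crossing a given lift $\ell$ are ordered like $\mathbb Z$ on each side of $\ell$. So an element fixing the endpoints of $\ell$ and of one crossing lift fixes those of all crossing lifts. The union of the lifts is connected and their endpoints are dense, which proves the claim.

The group $\pi$ has finitely many orbits of such pairs, so $[\Pi_\Gamma:\pi]<\infty$. Let $\pi_0$ be the normal core of $\pi$ in $\Pi_\Gamma$. Then $\Pi_\Gamma/\pi_0$ embeds in the mapping class group of $\mathbb H^2/\pi_0$. By Nielsen realization [Ke], $\Pi_\Gamma$ is isomorphic to a Fuchsian group of finite covolume. The minimal area of a hyperbolic orbifold gives $[\Pi_\Gamma:\pi]\le42|\chi(\bar S)|$.

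The groups $\Pi_\Gamma$ increase as $\Gamma$ shrinks, so they stabilize at a group $\Pi$. Every $h_\psi$ normalizes $\Pi$. Since $\Pi$ is finitely generated, it has finitely many subgroups of index $[\Pi:\pi]$. So $h_\psi$ normalizes $\pi$ for all $\psi$ in a finite index subgroup of $B$.

Such an $h_\psi$ induces an automorphism of $\pi$ that preserves parabolic elements. By the Dehn–Nielsen–Baer theorem, $h_\psi$ is the boundary map of some element of $\mathrm{Mod}^\pm(S)$ fixing $p$. Then $\varphi$ is conjugation by that element. ∎

### 5.4 Conclusion

**Lemma 10.** *For every $\psi\in A$, a finite index subgroup of $A_{\psi Z}$ is geometric.*

*Proof.* We show that $\psi Z$ arises from a once-punctured annulus satisfying the hypothesis of Theorem A. Lemma 9 then applies to it.

Put $\rho(x)=\psi^{-1}x\psi$. Lemma 9 holds for both $Z$ and $V$. So $\rho$ sends finite index subgroups of the $\mathrm{Mod}(S)$-stabilizers of $\psi Z$ and of $\psi V$ into $L$. Below, twists are replaced by suitable powers.

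By (3.1), the multicurves $\partial\psi Z$ and $\partial\psi V$ do not cross. If $\gamma\subset\partial\psi Z$, then Lemma 3 shows that $\rho(t_\gamma)$ acts trivially on $Z$. The same holds for $V$. Since $Z$ and $V$ overlap and cover $S$, the two multicurves share no curve.

Next, $\rho(t_\gamma)$ is a power of a single twist for each $\gamma\subset\partial\psi Z$. This is a standard rank argument (compare [Ki, §6.3]). Choose finitely many pants decompositions, each containing $\partial\psi Z$ or $\partial\psi V\cup\gamma$, whose only common curve is $\gamma$. Their twist groups give abelian subgroups of $L$ of rank $\xi$ that contain $y=\rho(t_\gamma)$ and have cyclic intersection. By maximality of the rank, each of them contains powers of the twists about all curves of $\sigma(y)$. This multicurve is nonempty because $\xi\ge2$. So a power of $y$ is a power of a single twist.

We deduce that $\partial\psi Z$ is a single curve. Distinct curves $\gamma$ give twists about distinct curves, since $\rho$ is injective.

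* If $Z^c$ is thick, then $Z^c\in\mathcal P$ and $\psi(Z^c)$ is disjoint from $\psi Z$. So each $\rho(t_\gamma)$ acts trivially on both $Z$ and $Z^c$, and is a power of $t_{\partial Z}$.
* If $Z^c$ is not thick, then $\Gamma^Z$ is generated by a power of $t_{\partial Z}$. So $\Gamma'^{\,\psi Z}$ is cyclic, and no other component of $S\setminus\partial\psi Z$ is thick. Its generator is thus a multitwist about all of $\partial\psi Z$, and $\rho$ sends it to a power of one twist.

In either case there is only one curve $\gamma$.

This curve separates. Otherwise $N$ would contain a power of a nonseparating twist, and hence a power of every such twist. One of $Z,V$ would then have positive genus and violate (∗). By symmetry, $\partial\psi V$ is also a single separating curve.

The characterization in the proof of Lemma 7 now gives $\psi V\supsetneq(\psi Z)^c$. Both $(\psi Z)^c$ and $(\psi V)^c$ are active. By (∗), the region between them has genus zero, so it contains a puncture. Joining that puncture to $\partial\psi Z$ within the region gives the required annulus. ∎

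The orbit $AZ$ is a finite union of $\mathrm{Mod}(S)$-orbits, say those of $\psi_1Z,\dots,\psi_rZ$. Thus
$$A=\bigcup_{i=1}^r\mathrm{Mod}(S)\,A_{\psi_iZ}\,\psi_i .$$
By Lemma 10, this is a finite union of cosets of $\mathrm{Mod}(S)$. Lemma 2 completes the proof of **Theorem A**. ∎

## 6. Proofs of the corollaries

*Proof of Corollary B.* Suppose that two disjoint subsurfaces with connected, non-isotopic boundaries support nontrivial elements of $N$. The region between them has a puncture or positive genus. In that region, choose an arc from the first boundary to a puncture, or a nonseparating arc from the first boundary to itself. A neighbourhood of this arc and that boundary is a pair of pants as in Theorem A. This proves McLeay's conjecture.

Now let $S$ be closed, with $g\ge2k+1$ and $k=\hat g(N)$. The region $Q$ in the definition of $\hat g$ is thick. By Lemma 1, a piece of genus $k$ with connected boundary is active, and hence so is every such piece. The surface contains two disjoint ones with positive genus between them. The previous paragraph then gives the Brendle–Margalit conjecture. ∎

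*Proof of Corollary C.* For part 1, if $2g+n\ge5$ then $S$ has two disjoint, distinct separating curves. Their twists lie in $N$, so Corollary B applies.

For part 2, consider a piece containing two crossing curves that are separating in $S$. It supports a nonabelian free subgroup of $\mathcal K(S)$, and hence a nontrivial element of each term of the derived series. When $2g+n\ge7$, we can choose $P$ so that both complementary pieces are of this kind:

| Surface | First piece | Second piece |
|---|---|---|
| $n=0$ | genus $2$, one boundary curve | genus $g-3$, two boundary curves |
| $g\ge2,\ n\ge1$ | genus $1$, one puncture, one boundary curve | genus $g-2$, $n-1$ punctures, two boundary curves |
| $g\le1$ | disc with three punctures | genus $g$, $n-4$ punctures, one boundary curve |

Theorem A now applies. Finally, $\mathcal K(S)$ acts trivially on $H_1(S)$, so its image modulo any term of the Johnson filtration is nilpotent. Each such term therefore contains a term of the derived series of $\mathcal K(S)$. ∎
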